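\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sech}{sech}

\title[Morse index and topology of transition layers]{On the Morse index of the Allen-Cahn functional and the topology of transition layers in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

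\begin{document}
\maketitle

\begin{abstract}
We prove that, in dimension three, the Morse index of a critical point of the Allen-Cahn functional bounds linearly the total curvature and the genus of its level sets, averaged over the transition layer. For entire solutions in $\R^3$ the constant is universal. This is the phase transition counterpart of the index estimates of Ros and Chodosh-M\'aximo for minimal surfaces. On a closed three-manifold the estimate holds uniformly in $\e$, with an additional term linear in the energy. If the Ricci curvature is positive, the index alone bounds linearly both the energy and the topology. No assumption is made on the energy or on the multiplicity of the interface.
\end{abstract}

\section{Introduction and Main Results}

Let $M$ be either $\R^3$ or a closed Riemannian manifold of dimension three. For $\e>0$, the Allen-Cahn functional on $M$ is
\[
E_\e(u)=\int_M\frac{\e|\nabla u|^2}{2}+\frac{W(u)}{\e},\qquad W(u)=\frac12(1-u^2)^2 .
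\]
Its critical points solve
\begin{equation}\label{AC}
\e^2\Delta u=W'(u).
\end{equation}
The Morse index of a solution is the largest dimension of a subspace of $C_c^\infty(M)$ on which the form $Q(\xi)=\int_M\e|\nabla\xi|^2+\e^{-1}W''(u)\xi^2$ is negative definite.

As $\e\to0$, solutions with bounded energy concentrate on minimal surfaces, and one would like to know how much of their geometry is controlled by the index. By computing the limit of the second inner variations, Le \cite{Le} showed that the index of a smooth limit interface of constant multiplicity is a lower bound for the indices of the solutions. The hypotheses were removed by Hiesmayr \cite{Hi} and Gaspar \cite{Ga}, and Chodosh and Mantoulidis \cite{CMa} proved an upper bound in the case of multiplicity one. These results concern the limit. They do not see handles that shrink to points as $\e\to0$, and they say nothing about an entire solution whose blow-down is a multiple plane.

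For minimal surfaces, the index controls the whole geometry. A complete two-sided minimal surface in $\R^3$ has finite index exactly when it has finite total curvature \cite{FC}. After work of Grigor'yan, Netrusov and Yau \cite{GNY} and of Ros \cite{Ros}, Chodosh and M\'aximo \cite{CM} proved that the index bounds the total curvature linearly, and that
\begin{equation}\label{CMineq}
2\gamma+4N-5\le 3\,\mathrm{index}
\end{equation}
for a surface of genus $\gamma$ with $N$ embedded ends. In closed manifolds of positive Ricci curvature, a linear bound for the first Betti number in terms of the index was conjectured by Schoen, Marques and Neves; see \cite{ACS} and, under an area bound, \cite{So}. Non-quantitative bounds for area and genus in terms of the index were obtained in \cite{CKM}.

For entire solutions of \eqref{AC} in $\R^3$, the known results describe what happens near infinity. Del Pino, Kowalczyk and Wei \cite{dPKW} constructed solutions of finite index and arbitrary genus. Florit-Simon \cite{FS} found the asymptotics of finite index solutions with quadratic energy growth. Using the classification of stable solutions \cite{CFFFS,L6}, Liu, Wang, Wei and Wu \cite{LWWW} proved that a solution of index $I\ge1$ has quadratic energy growth and at most $2I$ ends. Hu \cite{Hu} also proved quadratic growth, and showed that the zero set has finite total curvature outside a compact set. The argument of \cite{LWWW} is inspired by \eqref{CMineq}. It replaces harmonic one-forms by solutions of a Dirac equation, and these detect the ends but not the handles. Whether the topology of level sets is controlled by the energy and the index was asked in \cite{FS}, in the setting of closed four-manifolds.

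In this paper we prove linear bounds for the total curvature and the topology, both in $\R^3$ and on closed three-manifolds. We first fix some notation. Put $\nu=\nabla u/|\nabla u|$; integrands that involve $\nu$ are set to zero where $\nabla u=0$. The level set $\Gamma_t=\{u=t\}$ is a smooth surface for almost every $t$. We write $A$ for its second fundamental form, so that $|A|\le|\nabla\nu|$. We write $\genus(\Gamma_t)$ for the sum of the genera of its components and $b(\Gamma_t)$ for the sum of its $\mathbb Z_2$ Betti numbers.

\begin{theorem}\label{T1}
There is a universal constant $C$ such that every bounded solution of $\Delta u=W'(u)$ in $\R^3$ with finite Morse index $I$ satisfies
\begin{equation}\label{main1}
\int_{\R^3}|\nabla u|^2|\nabla\nu|^2+\int_{-1/2}^{1/2}\Big(\int_{\Gamma_t}|A|^2+\genus(\Gamma_t)\Big)dt\le C I .
\end{equation}
Moreover, there are $I$ balls of radius $C$ outside which every $\Gamma_t$ with $|t|\le\frac12$ is smooth and has $\int|A|^2\le CI$.
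\end{theorem}

\begin{remark}
Together with the bound on the number of ends in \cite{LWWW}, this gives the analogue of \eqref{CMineq} up to the value of the constants. Linear growth is optimal: the solutions built in \cite{dPKW} on the Costa-Hoffman-Meeks surface of genus $\gamma$ have index $2\gamma+3$. Our constant comes from a compactness argument and is not explicit. We average over $t$ because a particular level set may be singular inside the $I$ balls.
\end{remark}

\begin{remark}
We prove the stronger estimate
\begin{equation}\label{nonlocal}
\iint\frac{e^{-2|x-y|}}{|x-y|}\,(1-u(x)^2)(1-u(y)^2)\big(|\nabla u(x)||\nabla u(y)|-\nabla u(x)\cdot\nabla u(y)\big)\,dx\,dy\le CI .
\end{equation}
The left-hand side measures both the curvature of each layer and the exponentially small interaction between neighboring layers.
\end{remark}

\begin{theorem}\label{T2}
Let $M$ be a closed Riemannian three-manifold. There are $C,\e_0>0$, depending only on $M$, such that every solution of \eqref{AC} with $\e<\e_0$ and Morse index $I$ satisfies
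\begin{equation}\label{main2}
\int_M\e|\nabla u|^2|\nabla\nu|^2+\int_{-1/2}^{1/2}\Big(\int_{\Gamma_t}|A|^2+b(\Gamma_t)\Big)dt\le C\big(I+E_\e(u)\big).
\end{equation}
If $M$ has positive Ricci curvature, then also $E_\e(u)\le CI$, so that the left-hand side of \eqref{main2} is at most $CI$.
\end{theorem}

\begin{remark}
The number $\e_0$ does not depend on $I$ or on the energy, and both may tend to infinity as $\e\to0$. The last statement is the Allen-Cahn form of the conjecture of Schoen, Marques and Neves in dimension three.
\end{remark}

The proof does not use harmonic forms or spinors. We first replace $Q$ by a dual nonlocal form, using the Birman-Schwinger principle. The result is a nonlocal version of the Sternberg-Zumbrun inequality \cite{SZ}, with the same shape as the second variation of a nonlocal perimeter \cite{DdPW}. We test it with a partition of unity whose pieces each carry bounded curvature, and take a trace. The partition is built on one level set, in its hyperbolic metric. Its construction combines a decomposition in the spirit of Korevaar \cite{Ko}, \cite{GNY} and Hassannezhad \cite{Ha} with the fact, used in the same way by Cheng \cite{Ch}, that large hyperbolic discs have first eigenvalue close to $\frac14$. Cutting along the layers then costs less than one quarter of the total curvature. Separating the layers from one another costs one half, because the normals of neighboring layers are opposite. What is left is bounded by the index.

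\section{Proof of the Main Results}

We use two recent results. They are stated in the references for the potential $W/2$, which amounts to a dilation. Let $u$ be a bounded solution of $\Delta u=W'(u)$ in $\R^3$ with index $I$.

\begin{itemize}
\item[(A)] (\cite[Theorem 1.1]{CFFFS}, \cite[Theorem 1.1]{L6}.) If $I=0$, then $u\equiv\pm1$ or $u=\tanh(e\cdot x+a)$ with $|e|=1$.
\item[(B)] (\cite[Theorem 1.1]{LWWW}, \cite[Theorem 1.4]{FS}.) If $0<I<\infty$, then the energy of $u$ in $B_R$ is at most $C_uR^2$ for $R\ge1$. After a rotation, the zero set outside a compact set consists of at most $2I$ graphs $x_3=f_i(x')$, with $f_i(x')-b_i-c_i\log|x'|\to0$ as $|x'|\to\infty$.
\end{itemize}
Statement (B) is needed only for Theorem \ref{T1}.

\medskip
\noindent\emph{Conventions.} We prove the two theorems together. We have $|u|\le1$, and we may assume that $|u|<1$. In $\R^3$ we may also assume that $I\ge1$, by (A).

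In the closed case, set $\cE=E_\e(u)$ and let $\lambda\ge0$ be the least number such that $\Ric\ge-\lambda$. We then multiply the metric by $\e^{-2}$. From now on $\Delta u=W'(u)$, $\Ric\ge-\lambda\e^2$ and $\cE=\e^2E_1(u)$. The index and the left-hand side of \eqref{main2} are unchanged. In the Euclidean case, all terms containing $\cE$, $\lambda$ or a positive power of $\e$ are absent, and negative powers of $\e$ are read as $+\infty$. In both cases $|x-y|$ denotes distance, and balls of radius $r$ have volume at most $Cr^3$.

Let $L$ be a large integer, to be fixed at the end, and let $\e\le\e_0(L,M)$. The constants $c,C$ are universal in $\R^3$ and depend on $M$ in the closed case. The constants $C_L$ may also depend on $L$. By $o(1)$ we mean a quantity that tends to zero as $L\to\infty$, uniformly in $u$ and $\e\le\e_0$.

Put
\[
h=1-u^2,\qquad Z=\{|u|\le\tfrac12\},\qquad d=\dist(\cdot,Z).
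\]
Outside $Z$, the function $1-|u|$ solves $\Delta(1-|u|)=2|u|(1+|u|)(1-|u|)$. The coefficient is at least $\frac32$ and tends to $4$ as $|u|\to1$. The usual radial barriers and interior estimates give
\begin{equation}\label{decay}
h+|\nabla u|+|\nabla^2u|\le Ce^{-1.9\,d}.
\end{equation}
In the closed case, let $n_Z\ge1$ be the number of points in a maximal $1$-separated subset of $Z$. Since $|\nabla u|\le C$, \eqref{decay} gives
\begin{equation}\label{size}
c\,n_Z\le E_1(u)\le C\int_Me^{-d}\le Cn_Z .
\end{equation}

Let $G(x,y)>0$ be the Green function of $-\Delta+4$; we also write $G$ for the inverse operator. Put $G_0(r)=e^{-2r}/(4\pi r)$. In $\R^3$ we have $G=G_0(r)$ with $r=|x-y|$. In the closed case,
\begin{equation}\label{green}
G=(1+o(1))G_0(r)\ \text{ if } r\le\e^{-1/4},\qquad G\le\exp(-\e^{-1/4})\ \text{ otherwise}.
\end{equation}
Indeed, $\Delta r=2/r+O(\e^2r)$ for $r\le2\e^{-1/2}$. Hence, if $\zeta(r)$ is a cutoff between $\e^{-1/2}$ and $2\e^{-1/2}$, the functions $\zeta e^{\pm\e r}G_0\pm\exp(-\e^{-1/2})$ are an upper and a lower barrier for $G$.

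The main objects of the proof are
\begin{gather*}
\rho=6h|\nabla u|,\qquad k(x,y)=\rho(x)G(x,y)\rho(y),\qquad \mu=\rho\,(G\rho-|\nabla u|),\\
\cD(F)=\frac12\iint k(x,y)|F(x)-F(y)|^2,\\
\theta(x)=\frac12\int_{B(x,\e^{-1/4})}k(x,y)|\nu(x)-\nu(y)|^2dy .
\end{gather*}
In the last integral, vectors are compared by parallel transport along the minimizing geodesic. Note that $G\rho\le C$ and $|\mu|\le C\rho$. We set
\[
\cM=\int_M\mu,\qquad\cK=\int_M\theta,\qquad\cS=\int_M|\nabla u|^2|\nabla\nu|^2,\qquad\cR=\int_M\Ric(\nabla u,\nabla u).
\]
In $\R^3$, the left-hand side of \eqref{nonlocal} is a constant multiple of $\cK$.

Call $p\in Z$ \emph{good} if, in some normal coordinates centered at $p$ and for some $a\in\R$,
\[
\|u-\tanh(x_3+a)\|_{C^2(B_{L^2})}\le e^{-L^3}.
\]
Then $|a|\le1$, and on $B(p,L^2)$ we have
\begin{equation}\label{good}
h,\ |\nabla u|=(1+o(1))\sech^2(x_3+a),\qquad|\nu-e_3|+|\nabla\nu|\le e^{-L^3/2}.
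\end{equation}
In this ball each $\Gamma_t$ with $|t|\le\frac12$ is a single almost flat graph, which passes within distance $2$ of $p$. Let $\cB$ be the closure of the set of points of $Z$ that are not good.

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
The argument rests on five claims.

\begin{claim}[bad points]\label{Cbad}
The set $\cB$ is covered by $I$ balls of radius $C_L$.
\end{claim}

\begin{claim}[trace inequality]\label{Ctrace}
Let $F=(F_1,\dots,F_n)$ be a Borel map on $M$ with $|F|\le1$ and $\rho F\in L^1$. Then the quadratic form $a\mapsto\int(a\cdot F)^2\mu-\cD(a\cdot F)$ on $\R^n$ has at most $I$ positive eigenvalues, and
\[
\int_M|F|^2\mu-\cD(F)\le I\,\max_i\int_{\{F_i\ne0\}}\mu_+ .
\]
\end{claim}

\begin{claim}[total curvature]\label{Cmass}
We have $\cK<\infty$, $|\mu-\theta|\le C\e^2\rho$ and
\begin{equation}\label{massineq}
\cS+\cR\le\cM+C\lambda\cE,\qquad\cK\le\cM+(C\lambda+o(1))\cE+C_LI .
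\end{equation}
Moreover, $\int_{B(x,1)}|\nabla u||\nabla\nu|^2\le C$ for every $x$.
\end{claim}

For a compact surface $S$, possibly disconnected and with boundary, let $\chi_-(S)$ be the sum of $\max(-\chi,0)$ over its components, where $\chi$ is the Euler characteristic.

\begin{claim}[partition of unity]\label{Cpart}
Let $S$ be a compact Riemannian surface, $m$ a finite measure on $S$ without atoms, and $T>0$. There is a Lipschitz map $\Phi=(\varphi_1,\dots,\varphi_n):S\to[0,\infty)^n$ with $|\Phi|=1$ such that
\[
m(\{\varphi_i\ne0\})\le CT\ \text{ for all }i,\qquad\int_S|\nabla\Phi|^2\le\frac{2\pi}{3}\chi_-(S)+\frac{C\,m(S)}{T},
\]
where $C$ is universal.
\end{claim}

For the last claim, fix a regular value $t\in(-\frac12,\frac12)$. Put $\Gamma=\Gamma_t$ and $\Gamma^*=\{p\in\Gamma:\dist(p,\cB)\ge2\}$. Let $\pi:M\to\Gamma\cup\cB$ be a Borel choice of nearest point. Since $|x-\pi(x)|\le d(x)+2$, \eqref{decay} and Claim \ref{Cbad} give
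\begin{equation}\label{proj}
\rho(x)\le Ce^{-3.8|x-\pi(x)|},\qquad\int_{\{\dist(\pi(x),\cB)\le L^2\}}\rho\le C_LI .
\end{equation}

\begin{claim}[extension]\label{Cext}
Let $\Phi:\Gamma\cup\cB\to[0,\infty)^n$ be a Borel map with bounded support and $|\Phi|\le1$, which is locally Lipschitz near $\Gamma^*$. Then
\[
\cD(\Phi\circ\pi)\le\Big(\frac43+o(1)\Big)\int_{\Gamma^*}|\nabla\Phi|^2+\Big(\frac12+o(1)\Big)\cK+o(1)\cE+C_LI .
\]
\end{claim}

We first deduce the theorems from these claims.

\medskip
\noindent\emph{Choice of a level.} Put $V=|\nabla\nu|^2+\Ric(\nu,\nu)+2\lambda\e^2\ge0$. By \eqref{massineq},
\[
0\le\int_M|\nabla u|^2V\le\cN:=\cM+C_0\lambda\cE
\]
for a suitable constant $C_0$. On $\Gamma_t\setminus\cB$ we have $|\nabla u|=(1+o(1))(1-t^2)$, and $\int_{-1/2}^{1/2}(1-t^2)dt=\frac{11}{12}$. By the coarea formula, there is a regular value $t\in(-\frac12,\frac12)$ such that $\Gamma=\Gamma_t$ satisfies
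\begin{equation}\label{level}
\int_{\Gamma\setminus\cB}V\le\Big(\frac{12}{11}+o(1)\Big)\cN .
\end{equation}
If $e_1,e_2$ is an orthonormal basis of $T\Gamma$, the Gauss curvature of $\Gamma$ is
\begin{equation}\label{gauss}
K_\Gamma=\tfrac12\big(\Ric(e_1,e_1)+\Ric(e_2,e_2)-\Ric(\nu,\nu)\big)+\det A\ge-\tfrac12V .
\end{equation}

\medskip
\noindent\emph{Choice of a compact piece.} In $\R^3$, take a large radius $R$, and write $o_R$ for quantities that tend to zero as $R\to\infty$ with $u$ and $L$ fixed. The set $\cB$ is bounded, so distant points of $\Gamma$ are good and lie within distance $2$ of the zero set. By (B), for large $R$,
\begin{equation}\label{areainf}
\area\big(\Gamma\cap(B_{3R}\setminus B_R)\big)\le CIR^2 .
\end{equation}
Choose smooth functions $f_1,f_2,\eta$ with values in $[0,1]$ as follows. The function $f_1$ vanishes where $\dist(\cdot,\cB)\le1$, equals $1$ where $\dist(\cdot,\cB)\ge2$, and has $\|f_1\|_{C^2}\le C$. In $\R^3$, $f_2$ is a standard cutoff between $B_{2R}$ and $B_{3R}$, and $\eta$ is one between $B_R$ and $B_{2R}$. In the closed case, $f_2=\eta=1$. Let $f=f_1f_2$.

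By the coarea formula on $\Gamma$, the geodesic curvatures of the level curves of $f|_\Gamma$ satisfy
\[
\int_0^1\int_{\Gamma\cap\{f=\tau\}}|k_g|\,d\tau\le C\int_\Gamma|\nabla^2f|+|A||\nabla f|\le C_LI+o_R .
\]
Near $\cB$ we used Claim \ref{Cbad} and \eqref{good}. On $B_{3R}\setminus B_{2R}$ we used $|A||\nabla f|\le|A|^2+CR^{-2}$, \eqref{level} and \eqref{areainf}. So there is a regular value $\tau\in(0,1)$ such that the compact surface $S=\Gamma\cap\{f\ge\tau\}$ has $\int_{\partial S}|k_g|\le C_LI+o_R$. The Gauss-Bonnet formula on each component, \eqref{gauss} and \eqref{level} give
\begin{equation}\label{chi}
2\pi\chi_-(S)\le\Big(\frac6{11}+o(1)\Big)\cN+C_LI+o_R .
\end{equation}

\medskip
\noindent\emph{The test map.} Let $m$ be the restriction to $S$ of the image of $\mu_+dx$ under $\pi$. It has no atoms, because $\pi^{-1}(p)$ lies in the normal geodesic through $p$. By Claim \ref{Cmass}, $m(S)\le\cK+C\cE$. Let $\Phi_0$ be given by Claim \ref{Cpart} with $T=L$. Put $\Phi=\eta\Phi_0$ on $S$ and $\Phi=0$ on the rest of $\Gamma\cup\cB$. Since $|\Phi_0|=1$, we have $|\nabla\Phi|^2\le|\nabla\Phi_0|^2+|\nabla\eta|^2$ on $S$. By \eqref{areainf} and \eqref{chi},
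\[
\int_{\Gamma^*}|\nabla\Phi|^2\le\Big(\frac2{11}+o(1)\Big)\cN+o(1)(\cK+\cE)+C_LI+o_R .
\]

Let $F=\Phi\circ\pi$. By \eqref{proj}, $\rho F\in L^1$. We have $|F(x)|=1$ unless $\pi(x)$ is within distance $2$ of $\cB$ or, in $\R^3$, outside $B_R$. Hence $\int|F|^2\mu\ge\cM-C_LI-o_R$. Also $\int_{\{F_i\neq0\}}\mu_+\le CL$ for each $i$. We apply Claims \ref{Ctrace} and \ref{Cext} and let $R\to\infty$. This gives
\[
\cM\le\Big(\frac8{33}+o(1)\Big)\cN+\Big(\frac12+o(1)\Big)\cK+o(1)\cE+C_LI .
\]
By the second inequality in \eqref{massineq},
\[
\cN\le\Big(\frac{49}{66}+o(1)\Big)\cN+(C\lambda+o(1))\cE+C_LI .
\]
Since $\cN$ is finite, for large $L$ we can absorb the first term on the right. Using \eqref{massineq} once more, we arrive at
\begin{equation}\label{key}
\cK+\cS+\cR\le C_LI+(C\lambda+o(1))\cE .
\end{equation}

\medskip
\noindent\emph{Conclusion.} On $Z\setminus\cB$ we have $|\nabla u|\ge\frac12$. On $\cB$ we use Claim \ref{Cbad} and the last assertion of Claim \ref{Cmass}. Thus
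\begin{equation}\label{avg}
\int_{-1/2}^{1/2}\int_{\Gamma_t}|A|^2\,dt=\int_Z|\nabla u||A|^2\le2\cS+C_LI .
\end{equation}

In $\R^3$, fix a universal $L$ for which \eqref{key} holds. Then \eqref{key} and \eqref{avg} give \eqref{nonlocal} and bound the curvature terms in \eqref{main1}. Let $t$ be a regular value with $\int_{\Gamma_t}|A|^2<\infty$, and consider a component of $\Gamma_t$ of genus $\gamma\ge1$. If it is not compact, the theorems of Huber and Cohn-Vossen \cite{Hub} give $\gamma\le-\chi\le\frac1{2\pi}\int K_\Gamma^-$. If it is compact, then $\int K_\Gamma^+\ge4\pi$, and Gauss-Bonnet gives $\int K_\Gamma^-\ge4\pi\gamma$. Hence $\genus(\Gamma_t)\le\frac1{4\pi}\int_{\Gamma_t}|A|^2$, and \eqref{main1} follows.

Near a good point $p$, the normal solves $\operatorname{div}(|\nabla u|^2\nabla\nu)+|\nabla u|^2|\nabla\nu|^2\nu=0$, and $|\nabla\nu|\le1$. This is a linear elliptic system with bounded coefficients for $\nu$ minus its mean on $B(p,2)$. Interior estimates and the Poincar\'e inequality give $\sup_{B(p,1)}|\nabla\nu|^2\le C\int_{B(p,2)}|\nabla u|^2|\nabla\nu|^2$. Summing over a maximal $1$-separated subset of $Z\setminus\cB$, we get $\int_{\Gamma_t\setminus\cB}|A|^2\le C\cS$ for every $|t|\le\frac12$. This proves Theorem \ref{T1}.

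In the closed case, $\cR\ge-2\lambda\cE$, so \eqref{key} and \eqref{avg} bound the curvature terms in \eqref{main2}. Return to the original metric and embed $M$ isometrically in a Euclidean space. The Chern-Lashof inequality \cite{CL} gives $b(\Gamma_t)\le C\int_{\Gamma_t}(1+|A|^2)$. Moreover $\int_{-1/2}^{1/2}\area(\Gamma_t)dt=\int_Z|\nabla u|\le C\cE$. This proves \eqref{main2}.

If $\Ric>0$, then $\lambda=0$ and, in the rescaled metric, $\cR\ge c\e^2\int|\nabla u|^2$. By \eqref{good} and Claim \ref{Cbad}, $n_Z\le C\int|\nabla u|^2+C_LI$. So \eqref{size} gives $\cE\le C\cR+C_LI$, with $C$ independent of $L$. Inserting \eqref{key} and taking $L$ large, we obtain $\cE\le C_LI$. This proves Theorem \ref{T2}, and it remains to establish the claims.

\medskip
\noindent\emph{Proof of Claim \ref{Cbad}.} There is $R_L$ such that, for $\e$ small, $p\in Z$ is good whenever $u$ is stable in $B(p,R_L)$. Otherwise we obtain solutions that are stable in larger and larger balls centered at points that are not good, with metrics converging to the Euclidean one. A subsequence converges in $C^2_{\rm loc}$ to a stable solution in $\R^3$ with $|u(0)|\le\frac12$, and (A) gives a contradiction. Now take a maximal $2R_L$-separated family of points of $Z$ that are not good. The balls of radius $R_L$ around them are disjoint and unstable, so there are at most $I$ of them. The concentric balls of radius $3R_L$ cover $\cB$.

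\medskip
\noindent\emph{Proof of Claim \ref{Ctrace}.} Since $W''(u)=4-6h$, we have $Q(\xi)=\int|\nabla\xi|^2+4\xi^2-6h\xi^2$. Put $f=a\cdot F$ and $\xi=G(\rho f)\in H^1(M)$. Then $\int|\nabla\xi|^2+4\xi^2=\int\rho f\xi$, and
\[
6h\xi^2\ge2\rho f\xi-\frac{\rho^2f^2}{6h}=2\rho f\xi-\rho|\nabla u|f^2 .
\]
Therefore
\[
-Q(\xi)\ge\iint k(x,y)f(x)f(y)-\int\rho|\nabla u|f^2=\int f^2\mu-\cD(f).
\]
The map $a\mapsto\xi$ is linear and $C_c^\infty$ is dense in $H^1$, so the first assertion follows. By the Cauchy-Schwarz inequality, $f^2\le\sum_ia_i^2\mathbf 1_{\{F_i\ne0\}}$. Hence every eigenvalue of the form is at most $\max_i\int_{\{F_i\ne0\}}\mu_+$. The trace of the form is $\int|F|^2\mu-\cD(F)$, which gives the second assertion.

\medskip
\noindent\emph{Proof of Claim \ref{Cmass}.} Differentiating the equation gives
\begin{equation}\label{boch}
(-\Delta+4)\nabla u=6h\nabla u-\Ric(\nabla u).
\end{equation}
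Put $\beta=|\nabla u|\,(|\nabla\nu|^2+\Ric(\nu,\nu))$. Apply \eqref{boch} to $(|\nabla u|^2+\delta^2)^{1/2}$ and let $\delta\to0$. By Fatou's lemma,
\begin{equation}\label{kato}
(-\Delta+4)|\nabla u|\le\rho-\beta
\end{equation}
in the sense of distributions. Testing with a cutoff gives the last assertion of the claim. Also $G\rho-|\nabla u|\ge G\beta$, so $\cM\ge\int\beta\,G\rho$ by the symmetry of $G$.

If $\lambda=0$, then $\beta\ge0$ and $G\rho\ge|\nabla u|$, so $\cM\ge\cS+\cR$. If $\lambda>0$, then $\beta_-\le\lambda\e^2|\nabla u|$ and $G\rho\ge|\nabla u|-C\lambda\e^2$. By \eqref{kato} and \eqref{size}, $\int\beta_+\le CE_1(u)$. Thus
\[
\cM\ge\int|\nabla u|\beta_+-C\lambda\e^2\int\beta_+-C\int\beta_-\ge\cS+\cR-C\lambda\cE .
\]

In $\R^3$, \eqref{boch} says that $\nabla u=G(\rho\nu)$. Taking the inner product with $\nu(x)$ gives $\mu=\theta\ge0$, so $\cM=\cK$. We check that this number is finite. A cutoff $\eta_r$ between $B_r$ and $B_{2r}$, with $r\ge1$, has $\cD(\eta_r)\le Cr^{-2}\int_{B_{2r}}\rho\le C_u$ by (B). Suppose that $\int\mu=\infty$. Then there are $I+1$ functions $F_j=\eta_{r_j'}-\eta_{r_j}$ with disjoint supports and with $\int F_j^2\mu$ as large as we please, while $\cD(a\cdot F)\le4(I+1)C_u|a|^2$. The form in Claim \ref{Ctrace} is then positive definite on $\R^{I+1}$, which is impossible.

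In the closed case, fix $x$ with $\nabla u(x)\neq0$ and put $r=|x-\cdot|$. Let $X$ be the field obtained from $\nu(x)$ by radial parallel transport. For $r\le2\e^{-1/4}$ we have $|\nabla X|\le C\e^2r$ and $|\nabla^2X|\le C\e^2$. By \eqref{boch},
\[
(-\Delta+4)\langle\nabla u,X\rangle=\rho\langle\nu,X\rangle-P,\qquad P=\Ric(\nabla u,X)+2\langle\nabla^2u,\nabla X\rangle+\langle\nabla u,\Delta X\rangle .
\]
We cut off between $r=\e^{-1/4}$ and $r=2\e^{-1/4}$, use Green's formula at $x$, and estimate the error by \eqref{green}. This gives
\[
\mu(x)=\theta(x)+\rho(x)\Big(\int_{B(x,\e^{-1/4})}G(x,y)P(y)\,dy+O(\e^{10})\Big).
\]
Since $|P|\le C\e^2(1+r)$, we get $|\mu-\theta|\le C\e^2\rho$.

Suppose now that $x$ is within distance $L$ of a good point. On $B(x,L)$, up to errors $O(e^{-L^3/2})$, the vector $\nabla u$ is a positive multiple of $X$ and $\nabla^2u$ is a multiple of $X\otimes X$. Since $|X|=1$, we have $\langle\nabla_XX,X\rangle=0$ and $\langle X,\Delta X\rangle=-|\nabla X|^2$. Hence $P\ge-(C\lambda+o(1))\e^2$ on $B(x,L)$. The region $r>L$ contributes $o(1)\e^2$ to the integral. So $\mu(x)\ge\theta(x)-(C\lambda+o(1))\e^2\rho(x)$. For any other $x$, either $d(x)>L$ or the nearest point of $Z$ lies in $\cB$. By \eqref{decay}, \eqref{size} and Claim \ref{Cbad}, the integral of $\rho$ over these points is at most $o(1)E_1(u)+C_LI$. Integrating in $x$ gives the second inequality in \eqref{massineq}.

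\medskip
\noindent\emph{Proof of Claim \ref{Cpart}.} We may assume that $S$ is connected. The Dirichlet integral is conformally invariant, so we may give $S$ a metric of constant curvature with geodesic boundary \cite{OPS}. If $\chi(S)<0$, we take curvature $-1$; then $\area(S)=2\pi\chi_-(S)$. We work on the closed surface $\widehat S$, which is $S$ or its double, and restrict to $S$ at the end. If $\chi(S)\ge0$, we scale so that $\widehat S$ has diameter less than $1$. In all cases the curvature is at least $-1$. So, for $r\le1$, a ball of radius $2r$ has area at most $Cr^2$ and is covered by $C$ balls of radius $r/2$.

We split the constant function $1$ in steps, keeping track of a remainder $\psi$. At the start $\psi=1$. Let $m_\psi$ be the restriction of $m$ to $\{\psi>0\}$. Suppose that some unit ball has $m_\psi$-measure at least $T$. As $m$ has no atoms, there is a smallest dyadic $r\le1$ such that $m_\psi(B(x,r))\ge T$ for some $x$. By minimality, $m_\psi(B(x,2r))\le CT$. Let $\omega$ be the function that equals $0$ on $B(x,r)$, equals $\pi/2$ outside $B(x,2r)$, and is linear in the distance to $x$ in between. We record $\psi\cos\omega$ as a component of $\Phi$ and take $\psi\sin\omega$ as the new remainder.

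The recorded component is nonzero on a set of measure at most $CT$. The sum of the squares of the components and of the remainder is still $1$. The sum of their Dirichlet integrals increases by $\int\psi^2|\nabla\omega|^2\le C$. The total mass of $m_\psi$ drops by at least $T$. After at most $m(S)/T$ steps, therefore, every unit ball has $m_\psi$-measure less than $T$. If $\chi(S)\ge0$, we record $\psi$ as the last component and are done.

Let $\chi(S)<0$. The bottom of the spectrum of the hyperbolic plane $\mathbb H^2$ is $\frac14$. So there is a smooth radial function $f\ge0$, supported in a disc of universal radius $R_0$, with $\int f^2=1$ and $\int|\nabla f|^2\le\frac13$. Divide $\widehat S$ into finitely many Borel sets $U_i$ of diameter at most $1$, and let $\widetilde U_i\subset\mathbb H^2$ be their full preimages. Define
\[
\zeta_i(y)=\Big(\int_{\widetilde U_i}f\big(\dist(x,\tilde y)\big)^2dx\Big)^{1/2},
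\]
where $\tilde y$ is any lift of $y$. Then $\sum\zeta_i^2=1$, and the Cauchy-Schwarz inequality gives $\sum|\nabla\zeta_i|^2\le\frac13$ almost everywhere. The support of $\zeta_i$ lies within distance $R_0$ of $U_i$, so it is covered by $C$ unit balls. We record the functions $\psi\zeta_i$. Each is nonzero on a set of measure at most $CT$, and this last step adds at most $\frac13\area(S)$ to the Dirichlet integral over $S$.

\medskip
\noindent\emph{Proof of Claim \ref{Cext}.} Put $F=\Phi\circ\pi$. Since $F$ has nonnegative components and $|F|\le1$,
\begin{equation}\label{two}
|F(x)-F(y)|^2\le2 .
\end{equation}
For a pair $(x,y)$, write
\[
p=\pi(x),\qquad p'=\pi(y),\qquad\ell=|x-p|+|y-p'|,\qquad s=\ell+|x-y|\ge|p-p'| .
\]
By \eqref{green} and \eqref{proj}, the integral of $k$ over the pairs with $s>\e^{-1/10}$ is $O(\e^{10})$. This is $o(1)\cE$ by \eqref{size}. The integral of $k$ over the pairs for which $p$ or $p'$ is within distance $L^2$ of $\cB$ is at most $C_LI$. We discard both classes. For the remaining pairs, $p,p'\in\Gamma^*$ and
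\begin{equation}\label{kbound}
k(x,y)\le C\,\frac{e^{-2s-1.8\ell}}{|x-y|}.
\end{equation}
We shall also use the following consequence of \eqref{green} and \eqref{good}. If $q,q'$ are good, $|q-q'|\le r$ with $1\le r\le\e^{-1/10}$, and $|\nu(q)-\nu(q')|\ge1$, then
\begin{equation}\label{lower}
\iint_{B(q,1)\times B(q',1)}k(x',y')|\nu(x')-\nu(y')|^2\ge c\,G_0(r).
\end{equation}

\smallskip
\noindent\emph{Step 1: pairs with $s\le L$.} Write $x=\exp_p(z\nu(p))$, $y=\exp_{p'}(z'\nu(p'))$ and $p'=\exp_p^\Gamma(v)$, with $v\in T_p\Gamma$ and $|v|\le2L$. The geodesic $\gamma(\tau)=\exp^\Gamma_p(\tau v)$, $0\le\tau\le1$, stays in $\Gamma^*$. Let $g(z)=\tanh(z+\operatorname{artanh}t)$ and $\rho_0=6(g')^2$. By \eqref{green} and \eqref{good},
\[
k\,dx\,dy\le(1+o(1))\,\rho_0(z)\,G_0\big(\sqrt{|v|^2+(z-z')^2}\,\big)\,\rho_0(z')\,dp\,dv\,dz\,dz' .
\]
Also $|\Phi(p)-\Phi(p')|^2\le\int_0^1|d\Phi(\gamma'(\tau))|^2d\tau$. The geodesic flow of $\Gamma$ preserves $|v|$ and the measure $dp\,dv$. The average of $|d\Phi(v)|^2$ over the directions of $v$ is $\frac12|v|^2|\nabla\Phi|^2$. So these pairs contribute to $\cD(F)$ at most $(1+o(1))J\int_{\Gamma^*}|\nabla\Phi|^2$, where
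\[
J=\frac14\iint\rho_0(z)\rho_0(z')\int_{\R^2}|v|^2G_0\big(\sqrt{|v|^2+(z-z')^2}\,\big)\,dv\,dz\,dz' .
\]
The inner integral equals $\frac18(1+2|z-z'|)e^{-2|z-z'|}=4\,(G_1*G_1)(z-z')$, where $G_1(z)=\frac14e^{-2|z|}$ is the Green function of $-\partial_z^2+4$. Since $G_1*\rho_0=g'$, we find $J=\int(g')^2=\frac43$.

\smallskip
\noindent\emph{Step 2: rough pairs.} Call a pair with $s>L$ \emph{flat} if
\begin{equation}\label{flat}
B(x,10s^2)\cap\cB=\emptyset\qquad\text{and}\qquad\int_{B(x,10s^2)}\theta<e^{-3s/2},
\end{equation}
and \emph{rough} otherwise. Let $j\ge L$ be an integer. By Claim \ref{Cbad} and Chebyshev's inequality, the points $x$ that occur in rough pairs with $j<s\le j+1$ lie in a set of volume at most $C_Lj^6I+Cj^6e^{3j/2}\cK$. For each such $x$, \eqref{kbound} bounds the integral of $k$ over the corresponding points $y$ by $Cj^2e^{-2j}$. Summing over $j$ and using \eqref{two}, we see that rough pairs contribute at most $o(1)\cK+C_LI$.

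\smallskip
\noindent\emph{Step 3: the geometry of a flat pair.} We use normal coordinates at $x$. Since $s\le\e^{-1/10}$, treating the metric and parallel transport as Euclidean on $B(x,10s^2)$ causes errors $O(\e)=O(s^{-10})$, which are negligible below.

Let $q\in\Gamma\cap B(x,9s^2)$, and let $\omega$ be the oscillation of $\nu$ on $B(q,1)$. On this ball $k\ge c$ and $|\nabla\nu|\le1$. Hence $\omega^8\le C\int_{B(q,1)}\theta\le Ce^{-3s/2}$. It follows that $\nu$ varies by at most $s^{-3}$ along any curve in $\Gamma$ of length at most $4s^2$ that starts in $B(x,4s)$. So every $q\in\Gamma\cap B(x,4s)$ is the center of a piece $D_q\subset\Gamma$ that is a graph, with slope at most $s^{-2}$, over the disc of radius $3s^2$ in $T_q\Gamma$.

The part of $D_q$ over the disc of radius $s^2$ is connected and lies in the cylinder over $D_p$. It is therefore either contained in $D_p$ or disjoint from it. In the second case it stays on one side of $D_p$, while $|q-p|\le5s$. In both cases,
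\begin{equation}\label{pm}
\nu(q)=\pm\nu(p)+O(1/s)\qquad\text{for all }q\in\Gamma\cap B(x,4s).
\end{equation}

We assert that
\begin{equation}\label{dich}
\text{either}\quad p'\in D_p\qquad\text{or}\quad\nu(p')=-\nu(p)+O(1/s).
\end{equation}
Suppose that $p'\notin D_p$ and that \eqref{pm} holds at $p'$ with the plus sign. The line through $p'$ parallel to $\nu(p)$ meets $D_p$ at a point $\tilde p\neq p'$ with $|\tilde p-p'|\le s+1$. At both $\tilde p$ and $p'$, we have $u=t$ and the derivative of $u$ in the direction $\nu(p)$ is positive. So there is a point $q\in\Gamma$ between them where this derivative is nonpositive. By \eqref{pm}, $\nu(q)=-\nu(p)+O(1/s)$. One of $\tilde p,p'$ is within distance $(s+1)/2$ of $q$. Then \eqref{lower} gives $\int_{B(q,1)}\theta\ge ce^{-s}/s$, which contradicts \eqref{flat}. This proves \eqref{dich}.

\smallskip
\noindent\emph{Step 4: flat pairs with $p'\in D_p$.} Fix $j\ge L$ and consider such pairs with $j<s\le j+1$. Among the points $p$ that occur, choose a maximal family $\{p_i\}$ with mutual intrinsic distances at least $j$. Let $U_i$ be the part of $D_{p_i}$ over the disc of radius $4j$, and let $\Phi_i$ be the mean of $\Phi$ on $U_i$. The sets $U_i$ lie in $\Gamma^*$ and have bounded overlap, since any two that meet lie in a common almost flat graph. For each of our pairs, $p$ and $p'$ lie in a common $U_i$, and then
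\[
|\Phi(p)-\Phi(p')|^2\le2|\Phi(p)-\Phi_i|^2+2|\Phi(p')-\Phi_i|^2 .
\]
Since $|A|\le1$ on $\Gamma^*$, the area formula for the normal exponential map shows that the image under $\pi$ of the volume on $\{|x-\pi(x)|\le j+1\}$ has density at most $Cj^3$ on $\Gamma^*$. By \eqref{kbound} and the Poincar\'e inequality, our pairs contribute at most
\[
Ce^{-2j}j^2j^3\sum_i\int_{U_i}|\Phi-\Phi_i|^2\le Cj^7e^{-2j}\int_{\Gamma^*}|\nabla\Phi|^2 .
\]
The sum over $j\ge L$ is $o(1)\int_{\Gamma^*}|\nabla\Phi|^2$.

\smallskip
\noindent\emph{Step 5: flat pairs with opposite normals.} By \eqref{dich}, the remaining pairs have $\nu(p')=-\nu(p)+o(1)$. If $\ell\le L$, then \eqref{good} gives $|\nu(x)-\nu(y)|^2=4+o(1)$. By \eqref{two},
\[
|F(x)-F(y)|^2\le\big(\tfrac12+o(1)\big)|\nu(x)-\nu(y)|^2,
\]
so these pairs contribute at most $(\frac12+o(1))\cK$.

If $\ell>L$, we write \eqref{kbound} as
\[
k(x,y)\le Ce^{-1.8\ell}\Big(1+\frac{\ell}{|x-y|}\Big)G_0(s)
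\]
and apply \eqref{lower} to $p,p'$ with $r=s$. For $(x',y')\in B(p,1)\times B(p',1)$ we have $|x-x'|+|y-y'|\le\ell+2$. Therefore
\[
k(x,y)\le Ce^{-L/2}\Big(1+\frac1{|x-y|}\Big)\iint_{|x'-y'|<\e^{-1/4}}e^{-|x-x'|-|y-y'|}\,k(x',y')|\nu(x')-\nu(y')|^2\,dx'dy' .
\]
Integrating in $x$ and $y$ shows that these pairs contribute at most $Ce^{-L/2}\cK$.

Adding the contributions of Steps 1, 2, 4 and 5 proves Claim \ref{Cext}, and with it both theorems.
\end{proof}

\begin{remark}
The mechanism is easiest to see for a closed two-sided minimal surface $\Gamma$ in a three-manifold with $\Ric\ge0$. Put $V=|A|^2+\Ric(\nu,\nu)$, so that $V\ge2K_\Gamma^-$. Apply Claim \ref{Cpart} to the measure $V\,d\mathcal H^2$, and take the trace of the second variation over the components of $\Phi$. This gives $(\frac56-\frac CT)\int_\Gamma V\le CT\,\mathrm{index}(\Gamma)$. Hence $\int_\Gamma V$ and $\chi_-(\Gamma)$ are bounded by a universal multiple of the index. We claim no priority for this special case.
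\end{remark}

\end{document}
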